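# Brauer algebras, symmetric groups and the ascending chain condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Formanek and Lawrence proved in 1976 that the group algebra of the finitary symmetric group over a field of characteristic zero satisfies the ascending chain condition on two-sided ideals. We show that this fails over every field of positive characteristic, where there are in fact at least continuum many ideals. The same holds for tensor ideals in the Brauer category with parameter $-2m$. We also decide the question for the finitary Hecke algebra $\mathcal H_\infty(q)$ for every field and every parameter, except $q=-1$ in characteristic zero. In particular, the chain condition fails at all complex roots of unity of order at least three.

## 1. Introduction

Let $K$ be a field. Algebraic groups are regarded as group schemes over $K$. Let $U$ be a finite-dimensional vector space and $V$ a symplectic space of dimension $2m$. By Schur–Weyl duality ([CP], [DDH]), the natural homomorphisms
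$$K\mathfrak S_d\to \operatorname{End}_{GL(U)}(U^{\otimes d}),\qquad B_d(-2m)\to \operatorname{End}_{Sp(V)}(V^{\otimes d})\tag{1.1}$$
are surjective in every characteristic. Here $B_d(\delta)$ is the Brauer algebra. In each case one element generates the kernels for all $d$ (see [HX] for the symplectic case).

The same algebras act on the tensor powers of an object, or of a self-dual object, in any $K$-linear symmetric monoidal category. It is natural to ask whether the kernels can always be described by finitely many relations.

For symmetric groups this is a question about two-sided ideals in the group algebra of $\mathfrak S_\infty=\bigcup_d\mathfrak S_d$. For Brauer algebras it concerns the *Brauer category* $\mathcal B(\delta)$ (see [LZ]). Its objects are $0,1,2,\dots$, its morphisms are linear combinations of Brauer diagrams, and $\operatorname{End}(d)=B_d(\delta)$. A *tensor ideal* is a family of subspaces of the morphism spaces which is closed under composing and tensoring with arbitrary morphisms. We write ACC for the ascending chain condition. In characteristic zero the answer is known.

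**Theorem 1.2** ([FL], [C1]). *Suppose that $\operatorname{char}K=0$. Then $K\mathfrak S_\infty$ satisfies ACC on two-sided ideals, and $\mathcal B(\delta)$ satisfies ACC on tensor ideals for every $\delta\in K$.*

In characteristic $p$, the maximal ideals of $K\mathfrak S_\infty$ were found by Baranov and Kleshchev [BK] for $p>2$ and by Coulembier [C3] for $p=2$. Kemer [Ke] showed that every non-zero ideal contains a symmetrizer and an antisymmetrizer. These ideals also play a role in the structure theory of tensor categories [C2]. To our knowledge it has remained open whether Theorem 1.2 extends to characteristic $p$.

We show that it does not. Call an infinite sequence *independent* if no term belongs to the ideal generated by all the other terms. We use the same word for tensor ideals and for submodules. Distinct subsets of an independent sequence generate distinct ideals. So ACC fails and there are at least $2^{\aleph_0}$ ideals.

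For $q\in K^\times$ let $\mathcal H_d(q)$ be the Hecke algebra of $\mathfrak S_d$, with quadratic relation $(T_i-q)(T_i+1)=0$. Put $\mathcal H_\infty(q)=\bigcup_d\mathcal H_d(q)$, so that $\mathcal H_\infty(1)=K\mathfrak S_\infty$. Let $e$ be the least positive integer with $1+q+\dots+q^{e-1}=0$, and put $e=\infty$ if there is none. Our main results are the following.

**Theorem 1.3.** *Suppose that $\operatorname{char}K=p>0$. Then $K\mathfrak S_\infty$ contains an independent sequence. More generally, so does $\mathcal H_\infty(q)$ whenever $e<\infty$.*

**Theorem 1.4.** *Suppose that $\operatorname{char}K=p>0$, and let $m\in\mathbb Z$. Then $\mathcal B(-2m)$ contains an independent sequence of morphisms $b_i\in B_{d_i}(-2m)$.*

**Theorem 1.5.** *Suppose that $\operatorname{char}K=0$ and $3\le e<\infty$. Then $\mathcal H_\infty(q)$ does not satisfy ACC on two-sided ideals.*

All three theorems are deduced, through Schur–Weyl duality, from statements about tensor ideals of tilting modules. In positive characteristic we use skew Howe duality to pass to submodules of one Weyl module for a group of infinite rank, and we construct these submodules with Frobenius twists. In characteristic zero we use coherent sheaves on the nilpotent cone of $\mathfrak{sl}_4$.

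The closest earlier work is that of Coulembier, Etingof and Ostrik [CEO]. They classify the prime tensor ideals of tilting modules for quantum groups, discuss all tensor ideals in rank two, and point out that infinitely many tensor ideals may contain the same objects. The study of tilting modules through Howe duality goes back to [Do1] and [AR]; see also [BEEO]. Ganapathy ([G1], [G2]) found infinite ascending chains of $GL_\infty$-stable ideals in polynomial rings of positive characteristic, with the Frobenius map playing a central role in [G2]. The phenomenon behind Theorem 1.5 is related to Lusztig's example [Lu] of a $W$-graph which is not locally finite.

**Remark 1.6.** 1) If $e=\infty$, ideals of $\mathcal H_\infty(q)$ are determined by upward closed sets of Young diagrams, and ACC holds by the argument of [FL]. So the only Hecke algebra we leave undecided is $\mathcal H_\infty(-1)$ in characteristic zero.

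2) The determinant of the pairing $\operatorname{Hom}(2d,0)\times\operatorname{Hom}(0,2d)\to K$ in $\mathcal B(\delta)$ is a monic polynomial in $\delta$ whose complex roots are integers [W]. Hence in characteristic $p$ there is no proper non-zero tensor ideal when $\delta\notin\mathbb F_p$. For odd $p$ it follows that $\mathcal B(\delta)$ satisfies ACC if and only if $\delta\notin\mathbb F_p$. The only case we leave undecided is $p=2$, $\delta=1$.

3) In characteristic $p$, ACC also fails for the group algebra of the simple group $\mathfrak A_\infty$ of even finitary permutations. Indeed, $K\mathfrak S_\infty$ is a direct sum of two $K\mathfrak A_\infty$-bimodules, and the sub-bimodules of each correspond to the ideals of $K\mathfrak A_\infty$.

## 2. Tensor ideals and tilting modules

This section explains how tensor ideals of tilting modules give ideals of $\mathcal H_\infty(q)$. We write $\mathbf 1$ for the unit object and $\langle S\rangle$ for the tensor ideal generated by $S$. The first lemma is standard; compare [C1, Theorem 3.1.1].

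**Lemma 2.1.** *Let $f:\mathbf 1\to X$ and $f_j:\mathbf 1\to X_j$ $(j\in J)$ be morphisms in a $K$-linear braided monoidal category. Then $f\in\langle f_j\mid j\in J\rangle$ if and only if $f$ is a finite sum $\sum a_jf_j$ with $a_j:X_j\to X$.*

*Proof.* By the braiding, any morphism $\mathbf 1\to X$ in the ideal is a sum of morphisms $b(f_j\otimes \operatorname{id}_Y)c$ with $c:\mathbf 1\to Y$. Such a morphism equals $b(\operatorname{id}_{X_j}\otimes c)f_j$. The converse is clear. ∎

Let $G_q(n)$ be the quantum general linear group of [DD] over $K$. For $q=1$ it is $GL_n$. Let $V$ be its natural module and $\det$ its determinant module. Its tilting modules form a rigid braided monoidal category $\mathcal T_q(n)$. The indecomposable objects $T(\lambda)$ are indexed by the weights $\lambda_1\ge\dots\ge\lambda_n$. We write $\operatorname{add}Y$ for the class of direct summands of finite direct sums of copies of $Y$. We need the following facts.

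**Theorem 2.2** ([DPS], [Do2, Chapter 4]).

1) *The natural map $\varphi_d:\mathcal H_d(q)\to\operatorname{End}_{G_q(n)}(V^{\otimes d})$ is surjective.*

2) *If $\lambda$ is a partition of $d$ with at most $n$ parts, and no $e$ of its non-zero parts are equal, then $T(\lambda)\in\operatorname{add}V^{\otimes d}$.*

For a tensor ideal $I$ of $\mathcal T_q(n)$ put
$$I^\flat=\bigcup_{d\ge1}\varphi_d^{-1}(I).$$
For $x\in\mathcal H_d(q)$ we have $\varphi_{d+1}(x)=\varphi_d(x)\otimes\operatorname{id}_V$. So the union is increasing, and $I^\flat$ is a two-sided ideal of $\mathcal H_\infty(q)$.

**Lemma 2.3.** *Let $I,J$ be tensor ideals with $I^\flat\subseteq J^\flat$. Let $g\in I$ be a morphism between objects of $\operatorname{add}V^{\otimes d}$, where $d\ge1$. Then $g\in J$.*

*Proof.* By passing to matrix entries we may assume that $g\in\operatorname{End}(V^{\otimes d})$. Then $g=\varphi_d(x)$ for some $x\in I^\flat\subseteq J^\flat$. Hence $g\otimes\operatorname{id}_V^{\otimes N}\in J$ for some $N$.

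It remains to see that $h\in\langle h\otimes\operatorname{id}_V\rangle$ for every $h\in\operatorname{End}(V^{\otimes d'})$ with $d'\ge 1$. By the zigzag identity, the map
$$\operatorname{id}\otimes\operatorname{ev}:V^{\otimes d'}\otimes V^*\otimes V\to V^{\otimes d'}$$
has a section $s$. Thus $h=(\operatorname{id}\otimes\operatorname{ev})(h\otimes\operatorname{id}_{V^*}\otimes\operatorname{id}_V)s$, which lies in $\langle h\otimes\operatorname{id}_V\rangle$. ∎

## 3. The Weyl module $\Delta(n\omega)$

Throughout this section $\operatorname{char}K=p>0$. We treat two cases together: $H=GL_n$ (case A) and $H=Sp_{2n}$ (case C). The natural $H$-module is again denoted by $V$. Our reference for algebraic groups is [Ja].

**Theorem 3.1.** *Every residue class modulo $p$ contains a positive integer $n$ for which the category of tilting $H$-modules has an independent sequence of morphisms $f_i:\mathbf 1\to X_i$.*

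We first translate the theorem by Howe duality. Its proof then follows from three lemmas.

In case A let $G_m=GL_{2m}$, with torus characters $\varepsilon_j$ $(-m<j\le m)$ and simple roots $\alpha_i=\varepsilon_{i+1}-\varepsilon_i$ $(|i|<m)$. In case C let $G_m=Sp_{2m}$, with torus characters $\varepsilon_j$ $(0<j\le m)$ and simple roots $\alpha_0=2\varepsilon_1$ and $\alpha_i=\varepsilon_{i+1}-\varepsilon_i$ $(0<i<m)$. These labellings give embeddings $G_m\subset G_{m+1}$. A weight is a formal sum $\sum c_j\varepsilon_j$, which we restrict to each $G_m$. Put
$$\omega=\sum_{j>0}\varepsilon_j .$$

Define $H$-modules
$$\Phi_m=(\textstyle\bigwedge V)^{\otimes m}\otimes(\bigwedge V^*)^{\otimes m}\ \text{ in case A},\qquad \Phi_m=(\bigwedge V)^{\otimes m}\ \text{ in case C}.$$
The tensor factors are indexed by the same $j$ as the $\varepsilon_j$. There is a commuting action of $G_m$, defined over $\mathbb Z$, for which $\Phi_m\cong(\bigwedge K^{2m})^{\otimes n}$ and the vector $1$ has weight $n\omega$. The inclusion $\Phi_m\subset\Phi_{m+1}$ is $H\times G_m$-equivariant and splits over $H$.

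**Proposition 3.2** ([Do1, Section 3], [AR]). *The module $\Phi_m$ is tilting for both groups, and the map $\operatorname{Dist}(G_m)\to\operatorname{End}_H(\Phi_m)$ is surjective. The $G_m$-module $\Phi_m^H$ is the Weyl module of highest weight $n\omega$, generated by $1$.*

We recall how the last two assertions follow from the first. The dimensions of $\operatorname{End}_H(\Phi_m)$ and $\Phi_m^H$ do not depend on $K$. As a $G_m$-module, $\Phi_m$ is a full tilting module for the generalized Schur algebra attached to its dominant weights. So the image of $\operatorname{Dist}(G_m)$ is this algebra, whose dimension does not depend on $K$ either. Finally, $n\omega$ is a maximal weight of $\Phi_m$, so $1$ generates a Weyl module. Both assertions thus reduce to skew Howe duality in characteristic zero.

Let $\mathbf U=\bigcup_m\operatorname{Dist}(G_m)$. It is generated by the distribution algebras of the tori and the divided powers $E_i^{(a)},F_i^{(a)}$ of the simple root vectors. Let $\mathbf U_r\subset \mathbf U$ be the union of the distribution algebras of the $r$-th Frobenius kernels.

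By a *module* we mean a $\mathbf U$-module which is the direct sum of its weight spaces and is rational for each $G_m$. Its $r$-th Frobenius twist is written $M^{[r]}$. A *maximal vector* is a non-zero weight vector killed by all $E_i^{(a)}$ with $a>0$.

Put $\Delta(n\omega)=\bigcup_m\Phi_m^H$. By the universal property of Weyl modules, every module generated by a maximal vector of weight $n\omega$ is a quotient of $\Delta(n\omega)$. The simple module $L(\lambda)$ is the union of the simple $G_m$-modules $L_m(\lambda)$, by [Ja, II.2.11]. Steinberg's tensor product theorem holds for each $G_m$, and hence for these unions. We abbreviate $L(\omega)$ to $L$ and $L_m(\omega)$ to $L_m$.

**Corollary 3.3.** *Let $f_1,f_2,\dots$ be an independent sequence in the $\mathbf U$-module $\Delta(n\omega)$, with $f_i\in\Phi_{m_i}^H$. Then the morphisms $f_i:\mathbf 1\to\Phi_{m_i}$ are independent in the category of tilting $H$-modules.*

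*Proof.* Otherwise Lemma 2.1 gives a finite relation $f_i=\sum_{j\ne i}a_jf_j$ with $H$-maps $a_j$. Extend these maps to endomorphisms of a single $\Phi_m$. By Proposition 3.2 they come from $\mathbf U$, a contradiction. ∎

**Lemma 3.4.**

1) *Let $v$ be a maximal vector of weight $\mu$ with $\langle\mu,\alpha_i^\vee\rangle<p^r$ for all $i$. Then $\mathbf Uv=\mathbf U_rv$.*

2) *Let $v\in M$, and let $N$ be a submodule of $M$ contained in $\mathbf U_rv$. Let $M'=\mathbf Uv'$. Then the submodule of $M\otimes M'^{[r]}$ generated by $v\otimes v'$ contains $N\otimes M'^{[r]}$.*

*Proof.* 1) Frobenius kernels are normal, so $\mathbf U_r$ is stable under the adjoint action. For $x\in\mathbf U$ and $u\in\mathbf U_r$ we have
$$xuv=\sum \operatorname{ad}(x_{(1)})(u)\,x_{(2)}v .$$
If $x$ is one of the generators listed above, each $x_{(2)}$ can be taken to be a generator of the same kind. Every generator sends $v$ into $\mathbf U_rv$, since $F_i^{(a)}$ lies in $\mathbf U_r$ for $a<p^r$ and kills $v$ for $a\ge p^r$. Hence $\mathbf U_rv$ is a submodule.

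2) The Frobenius kernels act trivially on $M'^{[r]}$. So $\mathbf U_r(v\otimes v')$ contains $N\otimes v'$. For $y\in N$ and $x\in\mathbf U$ we have
$$y\otimes xv'=\sum x_{(1)}\bigl(S(x_{(2)})y\otimes v'\bigr),$$
where $S$ is the antipode. The right side lies in $\mathbf U(N\otimes v')$. Since $v'$ also generates $M'^{[r]}$, the claim follows. ∎

**Lemma 3.5.** *The module $L\otimes L$ has an infinite strictly ascending chain and an infinite strictly descending chain of submodules.*

*Proof.* Put $M=L\otimes L$ and $M_m=L_m\otimes L_m$. Then $M_m$ is the sum of the weight spaces $M_\xi$ for which $2\omega-\xi$ is in the root lattice of $G_m$. It is stable under all $E_i^{(a)}$. So $\mathbf UM_m$ is obtained from $M_m$ by applying the $F_i^{(a)}$, and comparing weights gives
$$\mathbf UM_m\cap M_{m+1}=\operatorname{Dist}(G_{m+1})M_m .$$

There is a non-zero $G_{m+1}$-map $\beta$ from $M_{m+1}$ to a one-dimensional module. In case A we have $L_{m+1}=\bigwedge^{m+1}K^{2m+2}$, and $\beta$ is the wedge product. In case C the module $L_{m+1}$ is self-dual, and $\beta$ is an invariant form. The coefficient of $\varepsilon_{m+1}$ is $1$ or $0$ in the weight of the target, but it is $2$ in every weight of $M_m$. Thus $\beta$ kills $\operatorname{Dist}(G_{m+1})M_m$. It follows that $\mathbf UM_m\subsetneq\mathbf UM_{m+1}$ for every $m$.

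The contravariant form on $L$ gives a non-degenerate contravariant form on $M$. The weight spaces of $M$ are finite-dimensional and mutually orthogonal. So the orthogonal complements of the $\mathbf UM_m$ form a strictly descending chain. ∎

The next lemma is the key step. It finds a Frobenius twist of $L$ inside the part of a Weyl module that is generated by the Frobenius kernels alone.

**Lemma 3.6.** *Let $2p\le k<3p$ and $s=p^4+k-1$. Let $v$ be the highest weight vector of $\Delta(s\omega)$. There is a submodule $N\subseteq\mathbf U_4v$ which has a quotient of the form $X\otimes L^{[4]}$ with $X\ne0$.*

*Proof.* Put $w=F_0^{(k)}v$. This vector lies in $\mathbf U_4v$, and it is non-zero because $k\le s$. It is killed by $E_i^{(a)}$ for $i\ne0$ and $a>0$. For $0<a\le k$ we have
$$E_0^{(a)}w=\binom{p^4-1+a}{a}F_0^{(k-a)}v=0,$$
since $0<a<p^4$. So $w$ is a maximal vector, of weight $\mu=s\omega-k\alpha_0$. We have $\langle\mu,\alpha_0^\vee\rangle=p^4-k-1$, and $\langle\mu,\alpha_i^\vee\rangle\le 2k<p^4$ for $i\neq0$. By Lemma 3.4,
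$$\mathbf Uw=\mathbf U_4w\subseteq\mathbf U_4v .$$

Fix $m>2k$. Let $G'$ be the Levi subgroup of $G_m$ with simple roots $\alpha_i$, $i\ne0$. It is $GL_m\times GL_m$ in case A and $GL_m$ in case C. The Weyl module $\operatorname{Dist}(G_m)v$ has a Weyl filtration over $G'$ [Ja, II.4.24]. The weights $s\omega-\sum c_i\alpha_i$ with $c_0=k$ give a $G'$-summand whose highest weight is $\mu$. Hence $w$ generates the Weyl module for $G'$ of highest weight $\mu$.

Up to a determinant twist, this Weyl module is $\Gamma^kA\otimes\Gamma^kB$ in case A and $\Gamma^{2k}A$ in case C. Here $\Gamma^d$ denotes the divided power, $A$ has weights $-\varepsilon_j$ $(j>0)$, and $B$ has weights $\varepsilon_j$ $(j\le0)$.

In a divided power, the monomials with all exponents less than $p$ span a submodule: it is the annihilator of the ideal generated by $p$-th powers in the dual symmetric algebra. These submodules are non-zero here because $m>2k$. So $\operatorname{Dist}(G')w$ contains a $G'$-maximal vector $z$ of weight
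$$\lambda=s\omega-\sum_{j>0}\gamma_j\varepsilon_j+\sum_{j\le0}\gamma_j\varepsilon_j,\qquad 0\le\gamma_j<p,$$
where the last sum is absent in case C.

All weights of $\mathbf Uw$ are at most $\mu$, and $\mu-\lambda$ involves only simple roots of $G'$. Thus $z$ is a maximal vector for $\mathbf U$. We have $\langle\lambda,\alpha_i^\vee\rangle<p$ for $i\ne0$, and
$$p^4\le s-2(p-1)\le\langle\lambda,\alpha_0^\vee\rangle\le s<2p^4 .$$
So $\lambda-p^4\omega$ is dominant and $p^4$-restricted. By Steinberg's theorem, $N=\mathbf Uz$ has the quotient $L(\lambda)\cong L(\lambda-p^4\omega)\otimes L^{[4]}$. ∎

**Proof of Theorem 3.1.** Take $k$ and $s$ as in Lemma 3.6, and put $n_0=s+p^4$. The tensor product of the highest weight vectors in $\Delta(s\omega)\otimes L^{[4]}$ generates a quotient of $\Delta(n_0\omega)$. By Lemma 3.4 this quotient contains $N\otimes L^{[4]}$. Therefore
$$X\otimes(L\otimes L)^{[4]}\quad\text{is a subquotient of}\quad D:=\Delta(n_0\omega).$$
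By Lemma 3.5, $D$ has chains of submodules $A_0\subsetneq A_1\subsetneq\cdots$ and $B_1\supsetneq B_2\supsetneq\cdots$.

Put $n=(1+p^6)n_0$. Since $n_0<p^6$, Lemma 3.4 shows that $D\otimes D^{[6]}$ is generated by its highest weight vector. So it is a quotient of $\Delta(n\omega)$.

For $i\ge1$ choose $a_i\in A_i\setminus A_{i-1}$ and $b_i\in B_i\setminus B_{i+1}$. The submodule
$$A_{i-1}\otimes D^{[6]}+D\otimes B_{i+1}^{[6]}$$
contains $a_j\otimes b_j$ for every $j\ne i$, but it does not contain $a_i\otimes b_i$. So these vectors are independent, and so are any lifts of them to $\Delta(n\omega)$. Now apply Corollary 3.3. Finally, $n\equiv k-1\pmod p$, and $k$ runs through all residue classes. ∎

## 4. The case of positive characteristic

We now prove Theorems 1.3 and 1.4. The modules $X_i$ of Theorem 3.1 need not be summands of tensor powers of the natural module. We correct this with one more Frobenius twist and the Steinberg module.

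In case A assume that $e<\infty$, and put $G=G_q(n)$ and $\rho=(n-1,\dots,1,0)$. In case C put $G=Sp_{2n}$, $e=p$ and $\rho=(n,\dots,2,1)$. From now on $V$ is the natural $G$-module. There is a Frobenius morphism $G\to H$, which is the usual one when $G=H$. Pullback along it is a fully faithful functor $X\mapsto X^{[1]}$.

Let $\mathrm{St}=T((e-1)\rho)$ be the Steinberg module. It is absolutely simple over the Frobenius kernel, and
$$\mathrm{St}\otimes T_H(\nu)^{[1]}\cong T\bigl((e-1)\rho+e\nu\bigr)\tag{4.1}$$
for every dominant weight $\nu$ of $H$. See [Ja, II.3.18, II.3.19, II.E.9] and [Do2, Chapter 3].

**Lemma 4.2.** *Let $f_i:\mathbf 1\to X_i$ be an independent sequence of morphisms of tilting $H$-modules. Then the morphisms*
$$u_i=f_i^{[1]}\otimes\operatorname{coev}:\mathbf 1\to X_i^{[1]}\otimes\mathrm{St}\otimes\mathrm{St}^*$$
*form an independent sequence of morphisms of tilting $G$-modules.*

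*Proof.* The targets are tilting by (4.1). If the sequence is not independent, Lemma 2.1 gives a relation $u_i=\sum_{j\ne i}a_ju_j$. The invariants of the Frobenius kernel in the target of $u_j$ form the submodule $X_j^{[1]}\otimes K\operatorname{coev}$. Hence $a_j$ restricts to a $G$-map $X_j^{[1]}\to X_i^{[1]}$, that is, to an $H$-map $a_j':X_j\to X_i$. Then $f_i=\sum_{j\ne i}a_j'f_j$, a contradiction. ∎

Take the $f_i$ from Theorem 3.1, and put $I_i=\langle u_i\rangle$ and $J_i=\sum_{j\ne i}I_j$. Thus $I_i\not\subseteq J_i$.

**Proof of Theorem 1.3.** We are in case A. Replacing $X_i$ by a direct summand, we may assume that it is homogeneous of degree zero. For $k>0$ consider
$$g_i=f_i^{[1]}\otimes\operatorname{id}:\ \mathrm{St}\otimes({\det}^k)^{[1]}\longrightarrow X_i^{[1]}\otimes\mathrm{St}\otimes({\det}^k)^{[1]} .$$
Since the category is rigid and $\det$ is invertible, $\langle g_i\rangle=I_i$.

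Choose $k$ large, depending on $i$. By (4.1), the source and target of $g_i$ are then sums of modules $T((e-1)\rho+e\nu)$, where $\nu$ is a partition of $nk$. These highest weights are partitions of one integer $d$ into distinct parts. By Theorem 2.2, both modules lie in $\operatorname{add}V^{\otimes d}$.

Since $g_i\notin J_i$, Lemma 2.3 gives an element $x_i\in I_i^\flat\setminus J_i^\flat$. The ideal $J_i^\flat$ contains $x_j$ for all $j\ne i$. So the $x_i$ are independent. ∎

**Proof of Theorem 1.4.** We are in case C. Choose $n\equiv m\pmod p$, so that $\mathcal B(-2m)=\mathcal B(-2n)$.

Let $\lambda=(p-1)\rho+p\nu$ with $\nu$ dominant. This is a partition into $n$ distinct parts. By Theorem 2.2, the tilting $GL_{2n}$-module of highest weight $\lambda$ is a summand of $V^{\otimes|\lambda|}$. Its restriction to $Sp_{2n}$ is therefore tilting and has highest weight $\lambda$, so it has $T(\lambda)$ as a summand.

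By (4.1) and the isomorphism $\mathrm{St}^*\cong\mathrm{St}$, the target of $u_i$ is thus a summand of a direct sum of tensor powers of $V$. Hence $I_i$ is generated by invariant tensors, and one of them lies outside $J_i$. It has even degree $2d_i$, so it corresponds to an endomorphism $h_i$ of $V^{\otimes d_i}$ with $h_i\in I_i\setminus J_i$.

The action of the Brauer algebras extends to a monoidal functor from $\mathcal B(-2n)$ to tilting $Sp_{2n}$-modules. It sends the crossing to minus the flip, and the cap and cup to the symplectic form and its copairing. By the theorem of Dipper, Doty and Hu [DDH, Theorem 1.4], $h_i$ is the image of some $b_i\in B_{d_i}(-2n)$. (For finite $K$, surjectivity follows by extending scalars.) The inverse image of $J_i$ is a tensor ideal which contains $b_j$ for all $j\ne i$ and does not contain $b_i$. ∎

## 5. The case of characteristic zero

In this section $\operatorname{char}K=0$ and $3\le e<\infty$, and we work in $\mathcal T=\mathcal T_q(4)$. The higher Frobenius kernels used in Section 3 are no longer available. Their place is taken by the following result.

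**Theorem 5.1.** *There are infinitely many dominant weights $\lambda=(a,b,-b,-a)$ with $\operatorname{Hom}(\mathbf 1,T(\lambda))\ne0$.*

The proof rests on a computation with coherent sheaves. Let $P=PGL_4(\mathbb C)$ act on the nilpotent cone $\mathcal N\subset\mathfrak{sl}_4(\mathbb C)$. For $r=1,2$ let $O_r$ be the orbit of square-zero matrices of rank $r$. Then $\dim O_1=6$ and $\dim O_2=8$. Put
$$Z=\overline{O_2}=O_2\cup O_1\cup\{0\},\qquad Y=Z\setminus\{0\}.$$
The variety $Z$ is normal and Cohen–Macaulay [KP]. Each orbit carries an invariant symplectic form. So the canonical sheaves of $Z$ and $O_1$ are equivariantly trivial.

The stabilizer of $\left(\begin{smallmatrix}0&I\\0&0\end{smallmatrix}\right)\in O_2$ is $PGL_2\ltimes R$. Here $R\cong M_2(\mathbb C)$ is the unipotent radical of the parabolic subgroup of type $(2,2)$, and $PGL_2$ is embedded diagonally in its Levi factor. Let $W_j$ be the simple $PGL_2$-module of dimension $2j+1$, and let $\mathcal W_j$ be the corresponding equivariant vector bundle on $O_2$. Its direct image $\mathcal M_j$ on $Y$ is a coherent reflexive sheaf, because the boundary has codimension two.

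**Lemma 5.2.** *There is a non-zero equivariant map $\mathcal M_j\to\mathcal O_{O_1}$.*

*Proof.* We have $\mathbb C[P/R]=\bigoplus_\lambda V_\lambda^*\otimes V_\lambda^R$, where $V_\lambda$ runs through the simple $P$-modules. The space $V_\lambda^R$ is the simple module of highest weight $\lambda$ for the Levi factor. The sheaf $\mathcal M_j$ is associated with the finitely generated $\mathbb C[Z]$-module
$$M=\Gamma(O_2,\mathcal W_j)=\bigoplus_\lambda V_\lambda^*\otimes(V_\lambda^R\otimes W_j)^{PGL_2}.$$

The linear functions on $Z$ lie in the component of $\mathbb C[P/R]$ indexed by $\theta=(1,0,0,-1)$, and $V_\theta^R=\mathbb C^2\otimes(\mathbb C^2)^*$. Apply Pieri's rule to the Levi factor. It shows that multiplication by a linear function increases one of $\lambda_1,\lambda_2$ by $1$ and decreases one of $\lambda_3,\lambda_4$ by $1$. Since $\lambda_2\ge\lambda_3$, the components with $(\lambda_2,\lambda_3)\ne(0,0)$ form a submodule.

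The $PGL_2$-module $V_{k\theta}^R=S^k\mathbb C^2\otimes (S^k\mathbb C^2)^*$ contains $W_j$ once if $k\ge j$, and not at all otherwise. So the quotient of $M$ by this submodule is
$$Q=\bigoplus_{k\ge j}V_{k\theta}^* .$$
Its module structure is given by equivariant maps $V_\theta^*\otimes V_{k\theta}^*\to V_{(k+1)\theta}^*$. Each is a scalar multiple of the Cartan product. The scalar is non-zero for large $k$, because $Q$ is finitely generated. Hence $Q$ agrees in large degrees with $\mathbb C[\overline{O_1}]=\bigoplus_{k\ge0}V_{k\theta}^*$. The two modules therefore define the same equivariant sheaf on $Y$. ∎

The pair $(O_2,\mathcal W_j)$ determines a simple perverse coherent sheaf on $\mathcal N$, for the middle perversity [AB, Section 4]. Let $\mathcal C_j$ be its shift which restricts to $\mathcal W_j$ on $O_2$. It is a complex on $Z$ with the following property. If $O\ne O_2$ is an orbit of codimension $2c$ in $Z$, then along $O$ the cohomology sheaves of $\mathcal C_j$ vanish in degrees $\ge c$, and the local cohomology vanishes in degrees $\le c$.

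**Lemma 5.3.** *If $j\ge2$, then $H^2(Z,\mathcal C_j)^P\ne0$.*

*Proof.* The conditions along $O_1$, where $c=1$, give $\mathcal C_j|_Y=\mathcal M_j$. The condition at the origin, where $c=4$, gives $H^2(Z,\mathcal C_j)=H^2(Y,\mathcal M_j)$.

The sheaf $\mathcal M_j$ is reflexive, so it is maximal Cohen–Macaulay in codimension two. By equivariance it is maximal Cohen–Macaulay on all of $Y$. It is also self-dual, since $W_j$ is. Thus the duality $R\mathcal Hom(-,\mathcal O_Y)$ fixes $\mathcal M_j$. It sends $\mathcal O_{O_1}$ to $\mathcal O_{O_1}[-2]$. Lemma 5.2 now gives
$$\operatorname{Ext}^2_Y(\mathcal O_{O_1},\mathcal M_j)^P\ne0 .$$
The local cohomology sheaves $\mathcal H^i_{O_1}(\mathcal M_j)$ vanish for $i<2$. Therefore
$$\operatorname{Ext}^2_Y(\mathcal O_{O_1},\mathcal M_j)=\operatorname{Hom}_Y\bigl(\mathcal O_{O_1},\mathcal H^2_{O_1}(\mathcal M_j)\bigr)\subseteq H^2_{O_1}(Y,\mathcal M_j).$$

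Consider the exact sequence
$$H^1(O_2,\mathcal W_j)^P\to H^2_{O_1}(Y,\mathcal M_j)^P\to H^2(Y,\mathcal M_j)^P .$$
We have just seen that its middle term is non-zero. Its first term is
$$H^1(PGL_2\ltimes R,W_j)=\operatorname{Hom}_{PGL_2}(R,W_j).$$
This vanishes for $j\ge2$, since $R\cong W_0\oplus W_1$. So the last term is non-zero. ∎

**Proof of Theorem 5.1.** Let $\Xi$ be the set of elements $x\ne1$ of the affine Weyl group of $\mathfrak{sl}_4$ which have minimal length in $\mathfrak S_4x\mathfrak S_4$. Every $x\in\Xi$ satisfies $xs_0<x$, where $s_0$ is the affine simple reflection. Write $x\cdot_e0$ for the dot action at level $e$. For $e\ge4$ the weight $0$ lies inside the fundamental alcove. For $e=3$ it lies on the $s_0$-wall and on no other wall. In both cases the weights $x\cdot_e0$, for $x\in\Xi$, are dominant and distinct.

We use two known theorems. The first is the tilting character formula ([S1, Section 7], [S2]; see [VV] for all $e$ in type A). It gives
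$$\dim\operatorname{Hom}(\mathbf 1,T(x\cdot_e0))=n_{1,x}(1)\qquad(x\in\Xi),\tag{5.4}$$
where $n_{1,x}$ is an antispherical Kazhdan–Lusztig polynomial. The left side is a tilting multiplicity for a $q$-Schur algebra, so it is the same for $G_q(4)$ and for Lusztig's quantum group. The right side does not depend on $e$.

The second is Bezrukavnikov's theorem [B2], which we apply at a fifth root of unity. The minimal double coset representatives $x$ are in bijection with the simple perverse coherent sheaves $IC_x$ on $\mathcal N$, and
$$H^\bullet(\mathbf u,T(x\cdot_50))\cong H^\bullet(\mathcal N,IC_x)$$
as ungraded $P$-modules. Here $\mathbf u$ is the small quantum group. Take $P$-invariants. Since tilting modules have no higher cohomology over the full quantum group, we obtain
$$n_{1,x}(1)=\dim H^\bullet(\mathcal N,IC_x)^P .$$

Let $x_j\in\Xi$ correspond to $(O_2,\mathcal W_j)$. By Lemma 5.3 and (5.4), $T(x_j\cdot_e0)$ has a non-zero invariant for every $j\ge2$.

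The bijection $x\mapsto IC_x$ is constructed from line bundles on the Springer resolution [B1], so it commutes with the diagram automorphism. That automorphism fixes $O_2$. It also fixes $\mathcal W_j$, which is the only simple equivariant bundle of rank $2j+1$ on $O_2$. Hence it fixes $x_j$, and $x_j\cdot_e0$ has the form $(a,b,-b,-a)$. ∎

Let $\mathcal S\subset\mathcal T$ be the full subcategory of direct sums of modules $T(a,b,-b,-a)$ with $a>0$. It is closed under duality. The next proof uses a filtration of Jantzen type, as in [An].

**Lemma 5.5.** *There are morphisms $f_i:\mathbf 1\to X_i$ with $X_i\in\mathcal S$ such that $f_i\notin\langle f_1,\dots,f_{i-1}\rangle$ for every $i\geq1$.*

*Proof.* Let $\Lambda=K[[t-q]]$, with maximal ideal $\mathfrak m$. Every $X\in\mathcal T$ lifts to a tilting module $X_\Lambda$ for the quantum group with parameter $t$. Morphism spaces between these lifts are free over $\Lambda$ and commute with base change. The composition pairing
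$$\operatorname{Hom}(X_\Lambda,\mathbf 1)\times\operatorname{Hom}(\mathbf 1,X_\Lambda)\to\Lambda$$
is non-degenerate, by semisimplicity over the fraction field.

Let $F^r(X)\subseteq\operatorname{Hom}(\mathbf 1,X)$ consist of the reductions of those morphisms whose pairings all lie in $\mathfrak m^r$. Define $F'^r(X)\subseteq\operatorname{Hom}(X,\mathbf 1)$ in the same way. Since morphisms lift, $F^r$ and $F'^r$ are subfunctors. By the elementary divisor theorem, $F^r(X)=0$ for $r$ large depending on $X$, and the functors $F^r/F^{r+1}$ and $F'^r/F'^{r+1}$ are dual to each other.

In characteristic zero the module $\mathrm{St}\otimes\mathrm{St}^*$ is injective. So $\operatorname{coev}:\mathbf 1\to\mathrm{St}\otimes\mathrm{St}^*$ factors through every non-zero morphism $\mathbf 1\to X$. It follows that $F^r=0$ as soon as $F^r(\mathrm{St}\otimes\mathrm{St}^*)=0$. Thus the filtration is finite.

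Now restrict all functors to $\mathcal S$, and suppose that the lemma is false. By Lemma 2.1, the subfunctors of $\operatorname{Hom}(\mathbf 1,-)$ satisfy ACC. Applying $X\mapsto X^*$, we see that those of $\operatorname{Hom}(-,\mathbf 1)$ do too. So each $F^r/F^{r+1}$ is noetherian and has a noetherian dual. It therefore has finite length, and hence so does $\operatorname{Hom}(\mathbf 1,-)$.

A simple functor is non-zero on only one isomorphism class of indecomposable objects. So only finitely many indecomposable objects of $\mathcal S$ have non-zero invariants. This contradicts Theorem 5.1. ∎

**Proof of Theorem 1.5.** Take the $f_i$ of Lemma 5.5, and put $I_i=\langle f_1,\dots,f_i\rangle$. A dominant weight $(a,b,-b,-a)$ with $a>0$ does not have three equal coordinates. By Theorem 2.2, $X_i\otimes\det^k\in\operatorname{add}V^{\otimes4k}$ for all large $k$. Hence, for large $k$,
$$g_i=f_i\otimes\operatorname{id}:\ X_i\otimes{\det}^{2k}\longrightarrow X_i\otimes X_i\otimes{\det}^{2k}$$
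is a morphism between objects of $\operatorname{add}V^{\otimes 8k}$.

The zigzag identity gives
$$f_i=(\operatorname{id}_{X_i}\otimes\operatorname{ev})(\operatorname{id}_{X_i\otimes X_i^*}\otimes f_i)\operatorname{coev},$$
so $\langle g_i\rangle=\langle f_i\rangle$. Thus $g_i\in I_i\setminus I_{i-1}$. By Lemma 2.3, the chain $I_1^\flat\subseteq I_2^\flat\subseteq\cdots$ is strictly ascending. ∎

**Remark 5.6.** Lemma 5.5 also shows that, over any field $k$ of characteristic $p$, ACC fails for tensor ideals of tilting modules already for $GL_4$. Let $\zeta$ be a root of unity of order $p^2$. Morphism spaces between tensor products of exterior powers of $V$ and powers of $\det$ are free over $\mathbb Z_p[\zeta]$ and commute with base change. Take a strictly ascending chain of subfunctors of $\operatorname{Hom}(\mathbf 1,-)$ over $\mathbb Q_p(\zeta)$, intersect it with these lattices, and specialize $\zeta$ to $1\in k$. All dimensions are preserved, so the chain remains strictly ascending.

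## References

[AB] D. Arinkin and R. Bezrukavnikov, Perverse coherent sheaves, *Mosc. Math. J.* **10** (2010), 3–29.

[An] H. H. Andersen, Filtrations and tilting modules, *Ann. Sci. École Norm. Sup.* **30** (1997), 353–366.

[AR] A. M. Adamovich and G. L. Rybnikov, Tilting modules for classical groups and Howe duality in positive characteristic, *Transform. Groups* **1** (1996), 1–34.

[B1] R. Bezrukavnikov, Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone, *Represent. Theory* **7** (2003), 1–18.

[B2] R. Bezrukavnikov, Cohomology of tilting modules over quantum groups and $t$-structures on derived categories of coherent sheaves, *Invent. Math.* **166** (2006), 327–357.

[BEEO] J. Brundan, I. Entova-Aizenbud, P. Etingof and V. Ostrik, Semisimplification of the category of tilting modules for $GL_n$, *Adv. Math.* **375** (2020), 107331.

[BK] A. Baranov and A. Kleshchev, Maximal ideals in modular group algebras of the finitary symmetric and alternating groups, *Trans. Amer. Math. Soc.* **351** (1999), 595–617.

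[C1] K. Coulembier, Tensor ideals, Deligne categories and invariant theory, *Selecta Math.* **24** (2018), 4659–4710.

[C2] K. Coulembier, Inductive systems of the symmetric group, polynomial functors and tensor categories, arXiv:2406.00892.

[C3] K. Coulembier, Maximal ideals in the finitary symmetric group algebra in characteristic two, arXiv:2608.18782.

[CEO] K. Coulembier, P. Etingof and V. Ostrik, Tensor ideals of abelian type and quantum groups, arXiv:2511.08859.

[CP] C. De Concini and C. Procesi, A characteristic free approach to invariant theory, *Adv. Math.* **21** (1976), 330–354.

[DD] R. Dipper and S. Donkin, Quantum $GL_n$, *Proc. London Math. Soc.* **63** (1991), 165–211.

[DDH] R. Dipper, S. Doty and J. Hu, Brauer algebras, symplectic Schur algebras and Schur–Weyl duality, *Trans. Amer. Math. Soc.* **360** (2008), 189–213.

[Do1] S. Donkin, On tilting modules for algebraic groups, *Math. Z.* **212** (1993), 39–60.

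[Do2] S. Donkin, "The $q$-Schur algebra," London Math. Soc. Lecture Note Ser. 253, Cambridge University Press, 1998.

[DPS] J. Du, B. Parshall and L. Scott, Quantum Weyl reciprocity and tilting modules, *Comm. Math. Phys.* **195** (1998), 321–352.

[FL] E. Formanek and J. Lawrence, The group algebra of the infinite symmetric group, *Israel J. Math.* **23** (1976), 325–331.

[G1] K. Ganapathy, Non-noetherian GL-algebras in characteristic two, arXiv:2408.04630.

[G2] K. Ganapathy, Ideal-theoretic non-noetherianity of polynomial functors in positive characteristic, arXiv:2506.15134.

[HX] J. Hu and Z. Xiao, On tensor spaces for Birman–Murakami–Wenzl algebras, *J. Algebra* **324** (2010), 2893–2922.

[Ja] J. C. Jantzen, "Representations of algebraic groups," 2nd ed., Amer. Math. Soc., 2003.

[Ke] A. R. Kemer, On ideals of the group algebra of an infinite symmetric group over a field of characteristic $p$, *Mat. Zametki* **92** (2012), 417–425.

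[KP] H. Kraft and C. Procesi, Closures of conjugacy classes of matrices are normal, *Invent. Math.* **53** (1979), 227–247.

[Lu] G. Lusztig, Nonlocal finiteness of a $W$-graph, *Represent. Theory* **1** (1997), 25–30.

[LZ] G. I. Lehrer and R. B. Zhang, The Brauer category and invariant theory, *J. Eur. Math. Soc.* **17** (2015), 2311–2351.

[S1] W. Soergel, Kazhdan–Lusztig polynomials and a combinatoric for tilting modules, *Represent. Theory* **1** (1997), 83–114.

[S2] W. Soergel, Character formulas for tilting modules over Kac–Moody algebras, *Represent. Theory* **2** (1998), 432–448.

[VV] M. Varagnolo and E. Vasserot, On the decomposition matrices of the quantized Schur algebra, *Duke Math. J.* **100** (1999), 267–297.

[W] H. Wenzl, On the structure of Brauer's centralizer algebras, *Ann. of Math.* **128** (1988), 173–193.
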